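\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\len}{len}
\renewcommand{\Re}{\operatorname{Re}}

\title{Small-Bias Sets of Logarithmic Size for\\
Permutation Groups and Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Alon--Roichman theorem, $O(\log|G|/\eps^2)$ random elements of a
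finite group $G$ form an $\eps$-biased set. We give a deterministic
polynomial-time algorithm that, from generators of any permutation group
$G$, constructs an $\eps$-biased set of size $O(\log|G|/\eps^{2+o(1)})$.
This answers a question of Arvind, Mukhopadhyay, Nimbhorkar and Vasudev. The
same bound holds for arbitrary direct products of groups given by their
tables, for solvable groups in which standard computations are efficient,
and for abelian groups given in binary. The last case answers a question of
Jalan and Moshkovitz. The main step shows that the deep layers of a nilpotent
group need far fewer generators than their orders suggest, and finds those
generators efficiently.
\end{abstract}

\section{Introduction}

A multiset $S$ in a finite group $G$ is \emph{$\eps$-biased} if
\[
\Bigl\|\Exp_{s\in S}\rho(s)\Bigr\|\le\eps
\]
for every nontrivial irreducible unitary representation (irrep) $\rho$. Over
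$\Z_2^k$ these are the small-bias spaces of Naor and Naor~\cite{NN}. In
general they are the generating sets of expanding Cayley graphs. Alon and
Roichman~\cite{AR} proved that $O(\log|G|/\eps^2)$ random elements suffice,
and Wigderson and Xiao~\cite{WX} derandomized this in time $\poly(|G|)$. For a
group given by generators, that running time can be exponential in the input.

Chen, Moore and Russell~\cite{CMR} gave efficient constructions for powers of
a fixed group, for direct products, and for smoothly solvable groups.
Jeronimo, Mittal, Roy and Wigderson~\cite{JMRW}, extending Ta-Shma's
work~\cite{TaShma}, later showed how to pass from constant bias to bias
$\eps$ at a cost of $\eps^{-2-o(1)}$ in any group. What remains is the
dependence on $G$. We obtain size
\begin{equation}\label{eq:main}
O\bigl(\log|G|\,/\,\eps^{2+o(1)}\bigr)
\end{equation}
in deterministic polynomial time in each of the settings below. The implied
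constant is absolute, and the $o(1)$ depends only on $\eps$.

\paragraph{Permutation groups and direct products}
Arvind, Mukhopadhyay, Nimbhorkar and Vasudev~\cite{AMNV} asked whether an
expanding set of size $O(\log|G|)$ can be computed in deterministic
polynomial time from generators of $G\le\Sym(m)$. They obtained size
$\tilde O(m^2)$ for solvable $G$ and $m^{O(1)}$ in general.
Theorem~\ref{thm:perm}, our main result, gives~\eqref{eq:main} for every
permutation group. In particular it does so for $G_1\times\cdots\times G_k$,
where~\cite{CMR} has $\poly(\max_i\log|G_i|,k,\eps^{-1})$.

\paragraph{Solvable groups}
For solvable groups whose derived factors have bounded exponent,
\cite{CMR} gives size $(\log|G|)^{1+o(1)}\poly(\eps^{-1})$. The recursion
of~\cite{AMNV} reduces the overhead to a power of the derived length, which
is still unbounded. Theorem~\ref{thm:solvable} removes both the overhead and
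the hypothesis on exponents, under the computational assumptions of
Definition~\ref{def:access}.

\paragraph{Abelian groups}
Following work on cyclic groups~\cite{AIKPS}, Jalan and Moshkovitz~\cite{JM}
obtained size $k(\log|A|)^{O(1)}/\eps^{2+o(1)}$ for $A^k$ with $A$ abelian.
They asked for $O(k\log|A|)$ at constant bias. Theorem~\ref{thm:abelian}
provides this, and we use it throughout.

\paragraph{Techniques}
Derandomized products combine sets for the layers of a normal series at
constant cost, provided that the sizes of those sets decay quickly. The
orders of the layers of a nilpotent group need not decay. We therefore treat
layer $d$ with a set that is smaller than its logarithmic order by a factor
superpolynomial in $d$, and let the earlier layers conjugate this set. That a
few orbits can expand a large module is due to Alon, Lubotzky and
Wigderson~\cite{ALW} and to Meshulam and Wigderson~\cite{MW}, who choose the
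orbits at random. We choose them deterministically, using an equivariant form
of the distance amplification of Alon, Edmonds and Luby~\cite{AEL}.

The factor $\log|G|$ in~\eqref{eq:main} is necessary for $\Z_2^k$, although
particular groups have much smaller expanding sets~\cite{KLN,LS}. We do not
remove the $o(1)$, which is present even in Ta-Shma's bound for $\Z_2^k$.
Only Section~\ref{sec:perm} uses the classification of finite simple groups.

\section{Derandomized products and amplification}
\label{sec:products}

Sets are multisets, logarithms are binary, and algorithms are deterministic.
A set in a quotient group is lifted arbitrarily. For a set or distribution
$S$ write $\rho(S)=\Exp_{s\in S}\rho(s)$. We say that $S$ has \emph{gap}
$\gamma$ on $\rho$ if $\Re\rho(S)\preceq1-\gamma$, where
$\Re X=(X+X^\dagger)/2$. Padding a set to a larger size by repeating it
cyclically at worst halves its gap.

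Our first lemma is an unbalanced version of the recursion
in~\cite{INW,RV,CMR,AMNV}.

\begin{lemma}\label{lem:product}
Given $S_1,\dots,S_k\subset G$ and $0<\eta\le1/2$, one can compute a set
$R\subset S_1\cdots S_k$ such that
$\norm{\rho(R)-\rho(S_1)\cdots\rho(S_k)}\le\eta$ for every unitary
representation $\rho$, and
\[
|R|\le\max_i\,|S_i|\,2^{O(\log^2(i/\eta))}.
\]
The running time is polynomial in $k$ and this bound.
\end{lemma}

\begin{proof}
First take two sets $S,S'$. Use an explicit expander with second singular
value at most $\delta$, degree $\delta^{-O(1)}$, and $N$ vertices, where
$N\ge\max(|S|,|S'|)/\delta$ is within a constant factor of this bound. Label
the vertices as evenly as possible by $S$ and by $S'$, and multiply the labels
along edges. Uneven labeling changes each average by at most $2\delta$. The
operator form of the expander mixing lemma,
$\norm{\Exp_{(u,v)}X_uY_v-\Exp X_u\Exp Y_v}\le\delta$ for contractions
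$X_u,Y_v$, then bounds the total error by $5\delta$.

In general, multiply the $S_i$ with $2^b\le i<2^{b+1}$ along a balanced tree
to get $P_b$, and form $P_0(P_1(P_2\cdots))$. At most $2^b$ multiplications
build or attach $P_b$; allow each of them error $\eta4^{-b}/2$. These errors
sum to at most $\eta$. A set in block $b$ passes through at most $2b+1$
multiplications, each enlarging it by a factor $(4^b/\eta)^{O(1)}$.
\end{proof}

Let $S^+$ consist of $S$, $S^{-1}$ and $2|S|$ copies of the identity, so that
$\rho(S^+)=(1+\Re\rho(S))/2\succeq0$. Applying Lemma~\ref{lem:product} to
$O(\gamma^{-1}\log(1/\eta))$ copies of $S^+$ gives the following.

\begin{corollary}\label{cor:amplify}
Given $S$ and $0<\gamma,\eta\le1/2$, one can compute a set
$\tilde S\subset\langle S\rangle$ of size $|S|\,2^{O(\log^2(1/\gamma\eta))}$
such that $\norm{\rho(\tilde S)}\le\eta$ whenever $S$ has gap $\gamma$ on
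$\rho$.
\end{corollary}

\begin{lemma}\label{lem:series}
Let $1=N_0\le\dots\le N_k=G$ be normal subgroups of $G$, and let $S_i$ be
$1/4$-biased on $N_i/N_{i-1}$. One can compute a $1/4$-biased set for $G$ of
size $O(\max_i|S_i|\,2^{O(\log^22i)})$.
\end{lemma}

\begin{proof}
Given a nontrivial irrep $\rho$, take the least $i$ with
$N_i\not\le\ker\rho$. Since $N_i$ is normal, it fixes no nonzero vector, so
$\norm{\rho(S_i)}\le1/4$. Lemma~\ref{lem:product} now gives a $1/2$-biased
set, and Corollary~\ref{cor:amplify} finishes the proof.
\end{proof}

Trivial factors are always omitted from such series. For small $\eps$ we use
the following result.

\begin{theorem}[\cite{JMRW}, Theorem 1.2]\label{thm:jmrw}
From a symmetric set $S\subset G$ whose bias is at most a constant less than
$1$, one can compute an $\eps$-biased set of size $O(|S|/\eps^{2+o(1)})$ using
$\poly(|S|/\eps)$ time and group operations.
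\end{theorem}

Thus to prove~\eqref{eq:main} it is enough to find a set of size $O(\log|G|)$
with constant gap on every nontrivial irrep.

\section{Abelian groups}
\label{sec:abelian}

\begin{theorem}\label{thm:abelian}
Given $N_1,\dots,N_k$ in binary, one can compute a $1/4$-biased set of size
$O(\log|A|)$ for $A=\prod_i\Z_{N_i}$ in polynomial time.
\end{theorem}

We write characters additively, as homomorphisms $\chi$ to
$\T=\mathbb{R}/\Z$, and put
$\widehat X(\chi)=\Exp_{x\in X}e^{2\pi i\chi(x)}$. For $\theta\in\T$, let
$\norm\theta$ be its distance from $0$. We need Spielman's code~\cite{Spielman}
over the integers. Chapman, Dinur and Lubotzky~\cite{CDL} adapted that code to
arbitrary groups; the quantitative form below is proved in
Appendix~\ref{app:code}.

\begin{lemma}\label{lem:code}
There is a constant $\delta>0$ such that, for each power of two $t$, one can
compute in time $\poly(t)$ a $4t\times t$ integer matrix $W_t$ with the
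following property. If $\theta\in\T^t$, $\eta\ge0$, and at most $\delta t$
coordinates of $W_t\theta$ have norm greater than $\eta$, then every
coordinate of $\theta$ has norm at most $2^{O(\log^32t)}\eta$.
\end{lemma}

To \emph{encode} a list of elements of $A$, pad it with zeros to a length $t$
that is a power of two and apply $W_t$.

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
A \emph{test of size $n$} is one of two things. It is either a subgroup of
order at most $2^n$, which is triggered by the characters that are nonzero on
it, or an element $x$, which is triggered by the $\chi$ with
$\norm{\chi(x)}\ge2^{-n}$. Let $n$ be large and $b=\lceil\log^4n\rceil$. We
replace a test of size $n$ by $O(n/b)$ tests of size $O(b)$, so that every
character triggering the old test triggers a constant fraction of the new
ones.

For an element $x$, list $2^{bj}x$ for $0\le j\le n/b$. If $\chi$ triggers
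$x$, then it has norm at least $2^{-b-1}$ on some member of the list. After
encoding, it has norm at least $2^{-O(b)}$ on a constant fraction of the
elements.

For a subgroup, compute its invariant factors $n_1\mid n_2\mid\cdots$ and
corresponding generators $e_i$. List all $2^{bj}e_i$ with $\log n_i>b$ and
$0\le j\le(\log n_i)/b$. There are at most $2n/b$ of these, and encoding them
handles every $\chi$ that is nonzero on one of these $e_i$.

Sort the other generators into classes, putting $e_i$ in class $c$ when
$2^{c-1}<\log n_i\le2^c$. If class $c$ has $r_c$ members, then
$\sum_c2^cr_c\le2n$. By divisibility, class $c$ generates a group of exponent
at most $2^{2^c}$. Encode each class, and deal the result evenly into
$J=\lceil n/b\rceil$ bins, repeating it if it has fewer than $J$ elements.
Each bin generates a subgroup of logarithmic order
$O(\sum_c2^c(1+r_c/J))=O(b)$. By Lemma~\ref{lem:code} with $\eta=0$, a
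character that is nonzero on some class is nonzero on a constant fraction of
the bins. Pad the two lists of tests to equal length and take their union.

Start with the test $A$ and $n=\lceil\log|A|\rceil$, and make this replacement
twice. We get $O(n/u)$ tests of size $u=O((\log\log n)^4)$. Each of them has a
set of $O(u)$ elements with gap $1/2$ on every triggering character. For a
subgroup, this follows from Hoeffding's inequality for random elements and a
union bound over $2^u$ characters. For an element $x$, use random multiples
$wx$ with $1\le w\le2^{u+3}$. Their expected bias is at most $1/16$, and it
suffices to take a union bound over a net of $2^{O(u)}$ values of $\chi(x)$.
Exhaustive search finds these sets in $2^{O(u^2)}\le\poly(n)$ steps. Their
union has size $O(n)$ and constant gap on every nonzero character. Apply
Corollary~\ref{cor:amplify}.
\end{proof}

\section{Small subgroups of modules over $p$-groups}
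\label{sec:modules}

\begin{definition}\label{def:access}
A finite solvable group is \emph{accessible} if the following can be computed
in time polynomial in the length of its description, which is at least
$\log|G|$: products and inverses; generators for commutator subgroups $[H,K]$;
an isomorphism, in both directions, between any abelian section and a product
of cyclic groups of prime-power order; and its upper Fitting series.
\end{definition}

Solvable sections of permutation groups are accessible~\cite{KL}. The groups
in this section and the next are assumed accessible. The first three
operations then apply to their sections as well.

Let a $p$-group $G$ act on a finite abelian $p$-group $A$. The \emph{length}
of $A$ is $\len A=\log_p|A|$, and the \emph{colength} of a subgroup is the
length of the quotient. Write $\chi^g(x)=\chi(gx)$, and write $\chi\perp V$ if
$\chi$ vanishes on $V$. The derived series is
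$G=G^{(0)}\ge G^{(1)}\ge\cdots$. If $I$ is the augmentation ideal of $\Z G$,
then $I^\ell$ kills every module of length $\ell$, and $g-1\in I^{2^a}$ for
$g\in G^{(a)}$. Hence
\begin{equation}\label{eq:depth}
G^{(a)}\text{ acts trivially on $A$ if every cyclic submodule has length at
most }2^a.
\end{equation}

\begin{proposition}\label{prop:module}
For $K\ge2$ there is an $a=O(\log^2K)$ with the following property. In time
polynomial in the input and $K$, one can compute a subgroup $V\le A$,
generated by at most $(\len A)/K$ elements, such that
\[
\Pr_{g\in G}[\chi^g\perp V]\le1/K
\]
for every character $\chi$ that is moved by $G^{(a)}$.
\end{proposition}

The proof uses a constructive variant of Flanders's theorem~\cite{Flanders},
proved in Appendix~\ref{app:pairings}. The \emph{rank} of a bilinear pairing
$Y\times Z\to\T$ of finite abelian $p$-groups is the colength of its left
radical, or equivalently of its right radical. A pairing that vanishes on
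$Y'\times Z'$ has rank at most the sum of the colengths of $Y'$ and $Z'$.

\begin{lemma}\label{lem:pairings}
Given $r$ and generators for a group $\mathcal B$ of pairings
$Y\times Z\to\T$, one can find in polynomial time either
\begin{enumerate}
\item a sum of generators with rank at least $r$, or
\item fewer than $r$ generators, each of rank less than $r$, such that all of
$\mathcal B$ vanishes on $Y'\times Z'$, where $Y'$ and $Z'$ are the
intersections of their left and right radicals.
\end{enumerate}
In the second case every member of $\mathcal B$ has rank less than $2r^2$.
\end{lemma}

For a module $C$, apply this to the pairings
$(\alpha,\psi)\mapsto\psi(\alpha y)$ with $y\in C$. Here $\alpha$ ranges over
the image of $\Z G$ in $\mathrm{End}(C)$ and $\psi$ over the characters of
$C$. The rank of this pairing is $\len(\Z Gy)$. So we find either a $y$ with
$\len(\Z Gy)\ge r$, or a submodule $C_1$ such that
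\begin{equation}\label{eq:bounded}
C_1\text{ and the image of $\Z G$ in }\mathrm{End}(C/C_1)
\text{ both have length less than }r^2.
\end{equation}
In the latter case every cyclic submodule of $C$ has length less than $2r^2$.

\begin{lemma}\label{lem:round}
Let $c=\len A\ge1$, $r\ge2$, $0<\eps\le1/2$ and $a_0=\lceil\log2r^2\rceil$.
There is a $\Lambda=2^{O(\log^2(r\eps^{-1}\log2c))}$ such that, in time
polynomial in the input and $\Lambda$, one can compute $V\le A$ with at most
$4c/(r\eps)+\Lambda$ generators and the following property. For each $\chi$
moved by $G^{(a_0)}$, either
\begin{enumerate}
\item $\Pr_g[\chi^g\perp V]\le\eps$, or
\item $\chi^g\not\perp V$ for all $g$ in a union of cosets of $G^{(a_0)}$ that
covers at least half of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build submodules $0=A_0<A_1<\cdots$. Given $A_{j-1}$, apply
Lemma~\ref{lem:pairings} to $A/A_{j-1}$, and stop if the second case occurs.
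Otherwise we have a cyclic submodule $B=\Z Gx$ of length at least $r$. Apply
the lemma to $C=pB+IB$, which has index $p$ in $B$. If it returns an element,
replace $x$ by that element and repeat. We end with $B=\Z Gx$ of length at
least $r$ and with $C_1\le C$ satisfying~\eqref{eq:bounded}. Define $A_j$ by
$A_j/A_{j-1}=B$, and call $B$ a \emph{piece}.

The ideal $I^{2r^2}$ kills every piece and the final quotient of $A$, so
$G^{(a_0)}$ acts trivially on all of them. If it moves $\chi$, there is
therefore a least $j$ with $\chi\not\perp A_j$. All conjugates of $\chi$
induce nonzero characters of this same piece $B$. Elements of $B$ that we put
into $V$ are lifted to $A_j$.

\medskip\noindent\emph{Pieces of length greater than $r^5$.}
Let $G_0$ be the kernel of the action on $C/C_1$. It can be computed along a
composition series of $C/C_1$, by taking successive kernels of homomorphisms
to abelian groups. Let $B_0\le C$ be the submodule generated by $C_1$ and all
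$(g-1)B$ with $g\in G_0$. By~\eqref{eq:bounded}, $G/G_0$ has fewer than $r^2$
generators $g$. The corresponding elements $(g-1)x$, together with $px$,
generate the module $C/B_0$, so $\len(C/B_0)<r^4$. Put into $V$ the element
$x$ and additive generators for $C_1$ and $C/B_0$. This uses at most
$2r^4\le2(\len B)/r$ elements.

If $\chi\not\perp C_1$ or $\chi\perp B_0$, then every conjugate of $\chi$ is
nonzero on one of these elements. Otherwise, for each conjugate $\chi'$, the
map $g\mapsto\chi'((g-1)x)$ is a homomorphism $G_0\to\T$. It is nonzero
because the elements $(g-1)x$ generate $B_0/C_1$ additively. So
$\chi'(gx)\ne0$ for at least half of the $g\in G_0$. In every case, at least
half of the conjugates of $\chi$ are nonzero on a chosen element. This event
depends only on the induced character of $B$, which gives conclusion~2.

\medskip\noindent\emph{Pieces of length at most $r^5$.}
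There are at most $c/r$ of these. Let $V^*$ be generated by lifts of their
generators $x$. We first find a nonempty $\Omega\subset G$ of size
$O(r^5\log2c)$ such that each of these pieces is generated by its $x$ under
$\langle\Omega\rangle$ alone.

Theorem~\ref{thm:abelian} and Lemma~\ref{lem:series}, applied to the derived
series, give a $1/4$-biased set $S\subset G$ of polynomial size. A proper
subgroup contains at most $5/8$ of $S$, as one sees from the permutation
representation on its cosets. If the $\langle\Omega\rangle$-module generated
by $x$ is not yet the whole piece, then its stabilizer in $G$ is proper. Hence
some element of $S$ enlarges this module for at least a quarter of the
unfinished pieces. Adding such elements to $\Omega$ halves the number of
unfinished pieces every $O(r^5)$ steps. At the end, each piece is spanned
additively by at most $r^5$ elements $wx$, where each $w$ is a word of length
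at most $r^5$ in $\Omega$.

Let $\pi(y)f(g)=f(gy)$ be the regular representation, with norms taken in
$L^2$ of the uniform probability measure on $G$. Put $P=\pi(\Omega^+)$. For
$\omega\in\Omega$ we have $1-\Re\pi(\omega)\preceq2|\Omega|(1-P)$. As
$0\preceq P\preceq1$, it follows that
$\norm{(1-\pi(\omega))P^L}^2\le2|\Omega|/L$. Choose $L$ and $1/\eta$
polynomial in $r\eps^{-1}\log2c$, and let $Y=\{y_1,\dots,y_q\}$ be the result
of applying Lemma~\ref{lem:product} to $L$ copies of $\Omega^+$ with error
$\eta$. We can arrange that
\begin{equation}\label{eq:smooth}
\norm{(1-\pi(\omega))\pi(Y)}\le\frac{\eps}{2r^{10}}\quad(\omega\in\Omega),
\qquad q^2\le\Lambda.
\end{equation}

Next put $k=\lceil\eps q/2\rceil$. We choose $V_1,\dots,V_q\le V^*$ so that
any $k$ of them generate $V^*$. Let $f\ge1$ be least with $p^f\ge q$, and
write $V^*/pV^*$ as an additive quotient of $(\F_{p^f}^{\,k})^b$, where
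$b=\lceil c/(rfk)\rceil$. Take distinct $\alpha_i\in\F_{p^f}$. Let $V_i$ be
generated by lifts of the images of an $\F_p$-basis of
$\bigl(\F_{p^f}\cdot(1,\alpha_i,\dots,\alpha_i^{k-1})\bigr)^b$. By
Vandermonde's determinant, any $k$ of the $V_i$ generate $V^*$ modulo $pV^*$,
and hence generate $V^*$. Together they have at most
$qfb\le2c/(r\eps)+q^2$ generators. Put all the subgroups $y_i^{-1}V_i$ into
$V$.

Suppose that the piece belonging to $\chi$ is one of these short pieces. Let
\[
Z=\{g:\chi^g\perp V\},\qquad T=\{g:\chi^g\not\perp V^*\},\qquad
u=\pi(Y)1_Z.
\]
If $gy_i\in Z$, then $\chi^g\perp V_i$. For $g\in T$ this happens for fewer
than $k$ indices, so $u\le\eps/2$ on $T$. For every $g\in G$, one of the
spanning words $w$ of the piece has $\chi(gwx)\ne0$, so that $gw\in T$. Thus
$u(g)\le\eps/2+\sum_w|u(g)-u(gw)|$. Averaging and using~\eqref{eq:smooth},
\[
\Pr[g\in Z]=\Exp u\le\frac\eps2+\sum_w\norm{(1-\pi(w))u}\le\eps.
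\]
This is conclusion~1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:module}]
Put $c=\len A$, $t=\lceil\log K\rceil$, $\eps=1/K$ and
$r=\lceil8K^2t\rceil$. For a large enough constant $D$, the inequality
$\log c\ge D\log^2K$ implies $\Lambda\le c/(2Kt)$. Let
$a=\max(ta_0,\lceil D\log^2K\rceil)$. If $\log c<D\log^2K$, then $G^{(a)}$
moves no character by~\eqref{eq:depth}, and we take $V=0$.

Otherwise apply Lemma~\ref{lem:round} to each of the acting groups
$G_i=G^{(ia_0)}$ with $0\le i<t$, and let $V$ be the sum of the results. It
has at most $c/K$ generators. Let $f_i$ be the maximum of
$\Pr_{g\in G_i}[\chi^g\perp V]$ over the characters moved by $G^{(a)}$. This
family of characters is $G$-invariant. Conditioning on the coset $gG_{i+1}$,
the lemma gives $f_i\le\max(\eps,f_{i+1}/2)$. Hence
$f_0\le\max(\eps,2^{-t})\le1/K$.
\end{proof}

\section{Nilpotent and solvable groups}
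\label{sec:solvable}

\begin{theorem}\label{thm:solvable}
For an accessible solvable group $G$, one can compute an $\eps$-biased set of
size $O(\log|G|/\eps^{2+o(1)})$ in time polynomial in the input and $1/\eps$.
\end{theorem}

Most of the work is in the nilpotent case. Until the last proof of this
section, $G$ is nilpotent with Sylow subgroups $G_p$, and $n=\log|G|$. We fix
a power of two $K\ge8$ and put
\[
h=K^2,\qquad s=2\log K+1,
\]
so that $4s\le h$. All constructions take time polynomial in the input and
$K$.

\paragraph{Abelian sections}
Proposition~\ref{prop:module} bounds the number of generators of $V$, whereas
Theorem~\ref{thm:abelian} charges for $\log|V|$. When elements have large
order, we will detect differences of characters instead.

\begin{lemma}\label{lem:pairs}
Let $G$ act on an abelian group $A$, let $X\subset A$, and let $\mathcal O$ be
a set of distinct conjugates of a character $\chi$. Suppose that for all
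distinct $\chi',\chi''\in\mathcal O$,
\[
\Pr_g\bigl[\,|\widehat X((\chi'-\chi'')^g)|>1/2\,\bigr]\le\delta.
\]
Then $X$ has gap $1/8$ on $\chi^g$, except with probability
$\sqrt{\delta+1/|\mathcal O|}$.
\end{lemma}

\begin{proof}
Call a character bad if $X$ does not have gap $1/8$ on it. Since
$1-\cos(\alpha-\beta)\le2(1-\cos\alpha)+2(1-\cos\beta)$, the difference $\psi$
of two bad characters has $|\widehat X(\psi)|>1/2$. Let $F(g)$ be the fraction
of $\chi'\in\mathcal O$ for which $(\chi')^g$ is bad. Then $\Exp F$ is the
probability in question, and $\Exp F^2\le\delta+1/|\mathcal O|$.
\end{proof}

\begin{lemma}\label{lem:section}
There is an $a=O(\log^2K)$ with the following property. Given $H\lhd G$, one
can compute a set $X\subset A=H/H'$ of size $O(1+n/K)$ such that, for every
$\chi$ moved by $G^{(a)}$, the set $X$ has gap $1/8$ on all but a $1/K$
fraction of the conjugates of $\chi$.
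\end{lemma}

\begin{proof}
Write $h=2^{k_0}$. For $k\ge k_0$, let $A_k$ be the subgroup of $A$ whose
$p$-part, for each $p$, consists of the elements killed by $p^{2^k}$. For
$k>k_0$, let $B_k$ be obtained from $A_k/A_{k-1}$ by reducing each $p$-part
modulo $p^{s+1}$. Let $r_{k,p}$ be the number of cyclic factors of the
$p$-part of $A$ with length greater than $2^{k-1}$. The $p$-part of $B_k$ has
length at most $(s+1)r_{k,p}$, and $\sum_{k,p}2^kr_{k,p}\log p\le4n$.

Apply Proposition~\ref{prop:module} with parameter $K^3$ to each primary part
of $A_{k_0}$ and of every $B_k$, and let $a'$ be the corresponding value of
$a$. Lift the generators obtained for $B_k$ to the same primary part of $A_k$.
All these generators together give a subgroup $V\le A$ with
\[
\log|V|\le\bigl(h+4(s+1)\bigr)n/K^3=O(n/K).
\]
Take $1/4$-biased sets for $V$ and for the nontrivial groups $B_k$, lifting
the latter to $A_k$. The set for $B_{k_0+i}$ has size $O(n/(2^iK))$. Combine
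these sets by Lemma~\ref{lem:product} with $\eta=1/4$. We get a set $X$ of
size $O(1+n/K)$ such that $|\widehat X(\psi)|\le1/2$ whenever
$\psi\not\perp V$, or $\psi|_{A_k}$ induces a nonzero character of some $B_k$.

Let $a=a'+s$ and suppose that $G^{(a)}$ moves $\chi$. Then for some $p$, the
group $N=G_p^{(a')}$ is such that $N^{(s)}$ moves $\chi$. If $N$ moves
$\chi|_{A_{k_0}}$, the choice of $V$ finishes the proof. So assume that it
does not.

A transitive $p$-group of degree $p^j$ has derived length at most $j$, so the
$N$-orbit of $\chi$ has more than $p^s$ elements. Choose a subgroup of $N$
containing the stabilizer of $\chi$ with index $p^s$, and let $\mathcal O$ be
the orbit of $\chi$ under this subgroup. Distinct members of $\mathcal O$ have
the form $\chi'$ and $(\chi')^z$, where $z\in N$ and $z^{p^s}$ fixes $\chi'$.
Their difference $\psi$ has $p$-power order, vanishes on $A_{k_0}$, and
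satisfies
\begin{equation}\label{eq:norm}
\sum_{j=0}^{p^s-1}\psi^{z^j}=0.
\end{equation}
Let $k$ be least with $\psi\not\perp A_k$, and let $\psi|_{A_k}$ have order
$p^f$.

If $f\le s+1$, every conjugate of $\psi$ induces a nonzero character of $B_k$.
If $f>s+1$, then $\psi'=p^{f-s-1}\psi|_{A_k}$ is a character of $B_k$ of order
$p^{s+1}$. It is moved by $z$, since otherwise~\eqref{eq:norm} would give
$p^s\psi'=0$. So $(\psi')^g$ is nonzero on $V\cap A_k$, and hence
$\psi^g\not\perp V$, except with probability $K^{-3}$. In both cases
Lemma~\ref{lem:pairs} applies, and $\sqrt{K^{-3}+p^{-s}}\le1/K$.
\end{proof}

\paragraph{Sections of class two}
Let $M\lhd G$ and $A=M/M'$, with primary parts $A_p$. Suppose that $\rho$ is
an irrep of $G$ for which $\rho(M')$ is central in $\rho(M)$. Each character
$\chi$ of $M'$ occurring in $\rho$ defines a pairing
$\beta_\chi(x,y)=\chi([x,y])$ on $A$. By Clifford's theorem these pairings are
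conjugate. Thus the order $p^{f_p}$ and the rank of the $p$-part of
$\beta_\chi$ depend only on $\rho$. Put $f=\max_pf_p$.

Let $M_j$ be the preimage of $\bigoplus_pp^jA_p$ in $M$. Let $\mathcal J$ be
the set of $j\ge h/2$ of the form $2^k$ or $3\cdot2^k$ for which
$M_j\ne M_{j+s}$.

\begin{lemma}\label{lem:forms}
There is an $r=K^{O(1)}$ with the following property. One can compute a set
$X\subset M$ of size $O(1+n/K)$, and sets $X_j\subset M_j$ of size $O(sn/j)$
for $j\in\mathcal J$, such that for every $\rho$ as above:
\begin{enumerate}
\item If $f\le h$ and some primary part of $\beta_\chi$ has rank at least $r$,
then $X$ has gap $1/64$ on $\rho$.
\item If $f>h$, then for some $j\in\mathcal J$ the group $\rho(M_j)$ is
abelian, and $X_j$ has gap $1/8$ on all but a $1/K$ fraction of the characters
of $M_j$ occurring in $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part~1, put $t=K^3$, $r_0=2ht^3+1$ and $r=2r_0^2$. Fix a prime $p$ for
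which the Sylow subgroup of $M$ has order $p^c$ with $c\ge r$; the other
primes cannot give rank $r$. The characters of $M'/[M',M]$ killed by $p^h$
give a group of pairings on $A_p/p^hA_p$, of length at most $c$. We build
$V_p\le A_p/p^hA_p$ in rounds, starting from $0$. At the start of a round, let
$U$ be the group of these pairings that vanish on $V_p\times V_p$.

Set $x_1=\dots=x_t=y_1=\dots=y_t=0$, and visit the $t^2$ positions $(i,j)$ in
turn. At each position, apply Lemma~\ref{lem:pairings} with threshold $r_0$ to
the members of $U$ that vanish on all current pairs $(x_{i'},y_{j'})$. In the
second case of that lemma, add the current $x$'s and $y$'s to $V_p$ and stop
altogether. Every pairing vanishing on $V_p\times V_p$ then has rank less than
$r$.

In the first case we obtain $\beta$ of rank at least $r_0$. Consider the
conditions
\[
\beta'(\xi,y_{j'})=0,\qquad\beta'(x_{i'},\zeta)=0
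\]
for all $i',j'$ and all $\beta'$ selected in this round, including $\beta$.
They confine each of $\xi$ and $\zeta$ to a subgroup of colength at most
$ht^3$, so they have a solution with $\beta(\xi,\zeta)\ne0$. Add $\xi$ to
$x_i$ and $\zeta$ to $y_j$. The values of the selected pairings change only at
position $(i,j)$. At the end of the round, each selected pairing is therefore
nonzero at its own position and zero at all earlier ones. Adding the $2t$
elements to $V_p$ then reduces $\len U$ by at least $t^2$.

Thus $V_p$ has at most $2c/t+2t\le4c/t$ generators, and $V=\prod_pV_p$
satisfies $\log|V|\le4hn/t=4n/K$. Let $X$ lift a $1/4$-biased set for $V$.
Under the hypothesis of part~1, $\beta_\chi$ is defined and nonzero on
$V\times V$. Its radical there contains at most $5/8$ of $X$, so
\[
\Re\Exp_{x,y\in X}e^{2\pi i\beta_\chi(x,y)}\le\tfrac58+\tfrac38\cdot\tfrac14
<\tfrac34 .
\]
The $\chi$-isotypic subspace of $\rho$ is $M$-invariant. For a unit vector $v$
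in it,
\[
|e^{2\pi i\beta_\chi(x,y)}-1|=\norm{\rho(xy)v-\rho(yx)v}
\le2\norm{\rho(x)v-v}+2\norm{\rho(y)v-v}.
\]
Squaring and averaging gives
$1/2\le32\langle v,(1-\Re\rho(X))v\rangle$, as required.

For part~2, let $X_j$ lift a $1/4$-biased set for $M_j/M_{j+s}$, a group of
logarithmic order at most $sn/j$. If $f>h$, choose $j$ of the form $2^k$ or
$3\cdot2^k$ with $f/2\le j\le3f/4$. Since $2j\ge f$, the group $\rho(M_j)$ is
abelian.

Let $\varphi$ be a character of $M_j$ occurring in $\rho$, let
$\chi=\varphi|_{M'}$, and choose $p$ with $f_p=f$. For some $p$-element
$x\in M$, the restriction of $\beta_\chi(x,\cdot)$ to $M_j$ has order
$p^{f-j}\ge p^s$. Replace $x$ by a power so that this restriction $\psi$ has
order exactly $p^s$. Then $\psi$ is a nonzero character of $M_j/M_{j+s}$, so
$j\in\mathcal J$. The conjugates of $\varphi$ under $\langle x\rangle$ are the
$p^s$ characters $\varphi+i\psi$. Their differences, and all $G$-conjugates of
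their differences, are nonzero characters of $M_j/M_{j+s}$. Apply
Lemma~\ref{lem:pairs} with $\delta=0$.
\end{proof}

\paragraph{Adding a layer}
The next lemma is a one-sided form of the zig-zag estimate for semidirect
products~\cite{ALW}. Its error is additive, which lets us apply it an
unbounded number of times.

\begin{lemma}\label{lem:layer}
Let $\rho$ be an irrep of $G$, and let $H\lhd G$ with $\rho(H)$ abelian. Let
$\mu$ be a distribution on $G$ whose image in $G/H$ is $\lambda$-biased.
Suppose that $X\subset H$ satisfies $|\widehat X(\chi)|\le\delta$ for all but
a $\delta$ fraction of the characters $\chi$ of $H$ occurring in $\rho$. Then
$\norm{\rho(\mu)\rho(X)}\le\lambda+2\sqrt\delta$.
\end{lemma}

\begin{proof}
The group $G/H$ permutes these characters transitively. Let $\pi$ be this
permutation representation, and let $P$ project onto the isotypic spaces of
the exceptional characters. Then $\norm{(1-P)\rho(X)}\le\delta$. For $v=Pv$,
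let $F(\chi)$ be the norm of the $\chi$-component of $v$. The triangle
inequality in each component gives
$\norm{\rho(\mu)v}\le\norm{\pi(\mu)F}$. Since $F$ is supported on a $\delta$
fraction of the orbit, its projection onto the constants has norm at most
$\sqrt\delta\,\norm F$. So $\norm{\rho(\mu)P}\le\lambda+\sqrt\delta$.
\end{proof}

\begin{proposition}\label{prop:nilpotent}
For nilpotent $G$, one can compute a $1/4$-biased set of size $O(\log|G|)$ in
polynomial time.
\end{proposition}

\begin{proof}
Let $d_0\ge12$ be a large constant. Theorem~\ref{thm:abelian} and
Lemma~\ref{lem:series} give a set $R_{d_0}$ of size $O(n)$ that is
$1/4$-biased on $G/G^{(d_0)}$.

Consider $d>d_0$ with $G^{(d-1)}\ne1$. The nilpotency class of $G$ is then at
least $2^{d-1}$, so $n\ge2^{d-1}$. Put $K=2^{\lceil\log^3d\rceil}$, take $a$
and $r$ from Lemmas~\ref{lem:section} and~\ref{lem:forms}, and define
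\[
M=G^{(d-2)},\qquad N=G^{(a)},\qquad Q=N^{(\lceil\log r\rceil)},\qquad
B=[M,Q].
\]
Since $a+\log r=O(\log^6d)$, we may choose $d_0$ so that $M\le Q'$. In
particular $M'\le B\le M$.

List the sets given by Lemma~\ref{lem:section} for $H=M'$ and for $H=B$, then
the set $X$ of Lemma~\ref{lem:forms}, and then the sets $X_j$ in increasing
order of $j$. Amplify each by Corollary~\ref{cor:amplify} with $\gamma=1/64$
and $\eta=d^{-4}$. Let $R_d$ be the derandomized product of the amplified
sets, with error $d^{-4}$. The sizes of the $X_j$ are bounded by a geometric
sequence starting at $O(n/K)$, so
\begin{equation}\label{eq:size}
|R_d|\le(1+n/K)\,2^{O(\log^2d)}.
\end{equation}

Let $\mu_d$ be the convolution of $R_{d_0},\dots,R_d$, in this order. We show
by induction that $\mu_d$ is $\lambda_d$-biased on $G/G^{(d)}$, where
\[
\lambda_{d_0}=1/4,\qquad\lambda_d=\lambda_{d-1}+3d^{-2}\le1/2.
\]
Irreps trivial on $M'=G^{(d-1)}$ are covered by the inductive hypothesis. So
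let $\rho$ be an irrep for which $\rho(M')$ is abelian and nontrivial. There
are four cases.

\begin{enumerate}
\item \emph{$\rho(N)$ does not centralize $\rho(M')$.} Then $N$ moves the
characters of $M'$ occurring in $\rho$, and Lemma~\ref{lem:section} applies to
$H=M'$.
\end{enumerate}
In the other cases $\rho(M')$ is central in $\rho(N)$, and hence in $\rho(M)$.
\begin{enumerate}
\setcounter{enumi}{1}
\item \emph{$f>h$.} Part~2 of Lemma~\ref{lem:forms} applies to some $H=M_j$.
\item \emph{$f\le h$ and some primary part of $\beta_\chi$ has rank at least
$r$.} By part~1 of Lemma~\ref{lem:forms}, one of the amplified sets has norm
at most $d^{-4}$ on $\rho$.
\item \emph{All primary parts of $\beta_\chi$ have rank less than $r$.} The
group $N$ fixes each $\chi$, so it acts on $M/M'$ modulo the radical of
$\beta_\chi$. By~\eqref{eq:depth}, $Q$ acts trivially on this quotient. Hence
$\rho(B)$ is central in $\rho(M)$, and in particular abelian. If $\rho(Q)$
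centralized $\rho(B)$, the three subgroups lemma would give
$\rho([Q',M])=1$. As $M\le Q'$, this would make $\rho(M')$ trivial. So
$Q\le N$ moves the characters of $B$ occurring in $\rho$, and
Lemma~\ref{lem:section} applies to $H=B$.
\end{enumerate}

In cases 1, 2 and 4 we have $H\ge G^{(d-1)}$, and one of the amplified sets
satisfies the hypothesis of Lemma~\ref{lem:layer} with $\delta=d^{-4}$. Apply
that lemma with $\mu$ equal to $\mu_{d-1}$ convolved with the amplified sets
that precede this one. The later factors are contractions, and replacing the
full product by $R_d$ costs $d^{-4}$. In all four cases, therefore,
$\norm{\rho(\mu_d)}\le\lambda_{d-1}+2d^{-2}+d^{-4}\le\lambda_d$.

Finally, apply Lemma~\ref{lem:product} to $R_{d_0},R_{d_0+1},\dots$ with error
$1/4$. The result is $3/4$-biased on $G$. The lemma multiplies the
bound~\eqref{eq:size} by another factor $2^{O(\log^2d)}$. Because
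$K\ge2^{\log^3d}$ and $n\ge2^{d-1}$, the size is $O(n)$. The same inequality
for $n$ shows that $K\le\poly(n)$, so the running time is polynomial.
Corollary~\ref{cor:amplify} reduces the bias to $1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
Let $G$ be solvable with Fitting subgroup $F$. By Gasch\"utz's theorem, $G/F$
acts faithfully and completely reducibly on $F/\Phi(G)$. The P\'alfy--Wolf
bound for such actions~\cite[Theorem~3.5]{ManzWolf} gives
$|G/F|\le|F|^{9/4}$, that is, $\log|G/F|\le\frac9{13}\log|G|$. So the $i$th
factor of the upper Fitting series has logarithmic order at most
$(9/13)^{i-1}\log|G|$. Apply Proposition~\ref{prop:nilpotent} to each factor.
Lemma~\ref{lem:series} combines the results into a $1/4$-biased set of size
$O(\log|G|)$, and Theorem~\ref{thm:jmrw} completes the proof.
\end{proof}

\section{Permutation groups and direct products}
\label{sec:perm}

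\begin{theorem}\label{thm:perm}
Given generators for a nontrivial group $G\le\Sym(m)$ and $\eps>0$, one can
compute an $\eps$-biased set for $G$ of size $O(\log|G|/\eps^{2+o(1)})$ in
deterministic time polynomial in the input and $1/\eps$.
\end{theorem}

The solvable radical and the socle of a quotient of a permutation group can be
computed in polynomial time. So can its composition factors, together with
faithful permutation representations of them~\cite{Luks,KL}. For the
nonabelian factors we assemble some known results. Write $\Pi_H=\rho(H)$ for
the projection onto the $H$-fixed vectors.

\begin{lemma}\label{lem:simple}
There are constants $C$ and $\gamma>0$ with the following property. Given a
nonabelian simple group $T\le\Sym(m)$, one can find in polynomial time
solvable subgroups $H_1,\dots,H_C$ such that
$\Exp_i\Pi_{H_i}\preceq1-\gamma$ in every nontrivial irrep of $T$.
\end{lemma}

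\begin{proof}
Every nonabelian finite simple group has a set of bounded size with gap at
least an absolute constant~\cite{KLN,BGT}. The cyclic subgroups generated by
its elements will do, because
$\Pi_{\langle g\rangle}\preceq(1+\Re\rho(g))/2$. If $|T|$ is at most a fixed
power of $m$, we find such a set by exhaustive search.

Kantor~\cite{Kantor} proved that there is a constant $c$ for which $|T|>m^c$
forces $T$ to be alternating or classical. In this case his algorithm finds,
in polynomial time, the natural permutation action of $T$, or its natural
module and form. For alternating groups we use Kassabov's explicit expanding
sets of bounded size~\cite{Kassabov}.

For classical groups, a standard basis gives opposite unipotent Sylow
subgroups $U$ and $U^-$, and $T=UU^-UU^-$ by~\cite{GLMS}. If a unit vector $v$
in a nontrivial irrep is within $\delta$ of the fixed spaces of both
subgroups, then $\norm{\rho(g)v-v}\le8\delta$ for all $g\in T$. The mean of
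$\norm{\rho(g)v-v}^2$ is $2$, so $\delta^2\ge1/32$. Thus $U$ and $U^-$
suffice. In every case we pad the list of subgroups by repetition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
First consider a section $T_1\times\dots\times T_k$ with nonabelian simple
factors. Multiply the subgroups from Lemma~\ref{lem:simple} coordinatewise, as
is done with cyclic subgroups in~\cite{CMR}, to get solvable groups
$H_i=\prod_jH_i(T_j)$ for $1\le i\le C$. A nontrivial irrep has no fixed
vector for some $T_j$, and $\Pi_{H_i}\preceq\Pi_{H_i(T_j)}$. Hence
$\Exp_i\Pi_{H_i}\preceq1-\gamma$. Theorem~\ref{thm:solvable} gives
$1/4$-biased sets $X_i$ for the $H_i$, and these satisfy
$\Re\rho(X_i)\preceq\frac14+\frac34\Pi_{H_i}$. After padding, their union has
constant gap. So the section has a $1/4$-biased set of size
$O(\max_i\log|H_i|)$.

Now put $L_0=1$. Let $R_i/L_{i-1}$ be the solvable radical of $G/L_{i-1}$, and
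let $L_i/R_i$ be the socle of $G/R_i$, a product of $k_i$ nonabelian simple
groups. By the preceding paragraph and Theorem~\ref{thm:solvable}, each factor
of the series $1\le R_1\le L_1\le R_2\le\cdots$ has a $1/4$-biased set whose
size is at most a constant times the logarithmic order of its largest solvable
subgroup. For the first three factors this is $O(\log|G|)$.

For the later factors, let $G$ permute the $k_i$ simple factors of $L_i/R_i$.
Modulo $L_i$, the kernel of this action embeds in a product of outer
automorphism groups of simple groups. These are solvable, so the kernel lies
in $R_{i+1}$. Thus $G/R_{i+1}$ is a quotient of a subgroup of $\Sym(k_i)$.

A solvable section of $\Sym(k_i)$ is an image of a solvable subgroup: take a
minimal subgroup mapping onto it, so that the kernel lies in its Frattini
subgroup. By Dixon's bound~\cite{Dixon} it has order at most $24^{k_i/3}$. The
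sets for $L_{i+1}/R_{i+1}$ and $R_{i+2}/L_{i+1}$ therefore have size $O(k_i)$.
Moreover, $4^{k_{i+1}}$ divides $|L_{i+1}/R_{i+1}|$, while a Sylow
$2$-subgroup of $\Sym(k_i)$ has order less than $2^{k_i}$. So
$k_{i+1}\le k_i/2$, and $k_1\le\log|G|$.

The sizes of the sets are thus bounded by a geometric sequence starting at
$O(\log|G|)$. Lemma~\ref{lem:series} and Theorem~\ref{thm:jmrw} complete the
proof.
\end{proof}

Letting each factor act regularly on itself gives our result for direct
products.

\begin{corollary}
Given multiplication tables for nontrivial groups $G_1,\dots,G_k$, one can
compute an $\eps$-biased set for $G_1\times\dots\times G_k$ of size
$O(\eps^{-2-o(1)}\sum_i\log|G_i|)$ in time $\poly(\sum_i|G_i|,1/\eps)$.
\end{corollary}

\appendix

\section{An integer code acting on the torus}
\label{app:code}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
The lossless expanders of~\cite{CRVW} give constants $\alpha>0$ and $D\ge4$
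with the following property. For every large power of two $u$ there is an
explicit $(u/2)\times u$ matrix $H_u$ of nonnegative integers, with column
sums $D$, in which any set $E$ of at most $\alpha u$ columns meets at least
$0.9D|E|$ rows. At least $0.8D|E|$ rows then have total weight exactly one on
$E$.

Suppose that the coordinates of $x\in\T^u$ outside such a set $E$ have norm at
most $\eta$, and that so do the coordinates of $H_ux$ outside a set $F$. A row
outside $F$ with weight one on $E$ bounds the corresponding coordinate of $x$
by $2Du\eta$. Each column meets at most $D$ rows. Hence
\begin{equation}\label{eq:peel}
\text{all but $0.2|E|+|F|/D$ coordinates of $x$ have norm at most }2Du\eta.
\end{equation}

For $t$ up to a constant $t_0$, let $W_t$ repeat $\theta$ four times. Take
$\delta<\min(\alpha,1/t_0)$, so that the lemma holds for these $t$. For larger
$t$ define
\[
W_t\theta=(\theta,\;y,\;H_{2t}y),\qquad y=W_{t/2}H_t\theta.
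\]
Suppose that at most $\delta t$ coordinates of $W_t\theta$ exceed $\eta$.
By~\eqref{eq:peel}, at most $\delta t/2$ coordinates of $y$ exceed $4Dt\eta$.
By induction, every coordinate of $H_t\theta$ is at most $4DtL_{t/2}\eta$,
where $L_{t/2}\ge1$ is the factor in the lemma for $t/2$. Now
apply~\eqref{eq:peel} to $\theta$ repeatedly, with $F$ empty. After
$O(\log t)$ rounds no exceptional coordinate remains. So we may take
$L_t=t^{O(\log t)}L_{t/2}$, which gives $\log L_t=O(\log^32t)$.
\end{proof}

\section{Groups of pairings of bounded rank}
\label{app:pairings}

\begin{proof}[Proof of Lemma~\ref{lem:pairings}]
For $i=1,2,\dots$, look for a generator $\beta_i$ and elements $y_i,z_i$ with
$\beta_i(y_i,z_i)\ne0$, where $y_i$ and $z_i$ lie in the left and right
radicals of all earlier $\beta_j$. If $\beta_i$ has rank at least $r$, return
it. If the search fails at some step $i\le r$, we are in the second case. Then
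$Y'$ and $Z'$ have colength less than $r^2$, which gives the last assertion of
the lemma.

Suppose that $r$ steps succeed. Put $Y_i=\langle y_i,\dots,y_r\rangle$ and
$Z_i=\langle z_i,\dots,z_r\rangle$. Working downward from $i=r$, we find a sum
of generators whose rank on $Y_i\times Z_i$ is at least $r-i+1$. Let $\gamma$
be the pairing found for $i+1$, with $\gamma=0$ at the start, and put
$\gamma'=\gamma+\beta_i$. These two pairings agree on $Y_{i+1}\times Z_i$ and
on $Y_i\times Z_{i+1}$, and they differ at $(y_i,z_i)$. We claim that one of
them has larger rank on $Y_i\times Z_i$ than on $Y_{i+1}\times Z_{i+1}$.

If not, there is a $y\in Y_{i+1}$ with $\gamma(y,\cdot)=\gamma(y_i,\cdot)$ on
$Z_i$, and a $z\in Z_{i+1}$ with $\gamma'(\cdot,z)=\gamma'(\cdot,z_i)$ on
$Y_i$. But then
\[
\gamma(y_i,z_i)=\gamma(y,z_i)=\gamma'(y,z_i)=\gamma'(y,z)=\gamma(y,z)
=\gamma(y_i,z)=\gamma'(y_i,z)=\gamma'(y_i,z_i),
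\]
a contradiction. We keep the pairing of larger rank, and at $i=1$ we have rank
at least $r$. All radicals and ranks are computed by integer linear algebra in
polynomial time.
\end{proof}

\end{document}
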